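\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheorem}{Main theorem}
\newtheorem*{nblemma}{Nested ball lemma}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hX}{\widehat{X}}

\begin{document}

\title{Alternating diagrams detect bounded distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a family of alternating knots has bounded distortion if and only if, in their reduced alternating diagrams, each crossing is interlaced with a bounded number of others. In particular, the distortion of the torus knots $T_{2,q}$ tends to infinity, and only finitely many two-bridge knots have distortion below any given bound.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

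Gromov's \textbf{distortion} of a tame knot type $K$ is
\[\delta(K)=\inf_{\gamma}\ \sup_{p\neq q\in\gamma}\frac{d_\gamma(p,q)}{|p-q|},\]
where $\gamma\subset\R^3$ ranges over all rectifiable curves of type $K$, and $d_\gamma$ measures distance along $\gamma$. Infinitely many knots, even prime ones, can be tied with uniformly bounded distortion \cite{gromov78,ohara}, and Gromov asked whether all knots can \cite{gromov83}. Pardon showed that they cannot, by bounding $\delta(K)$ below in terms of representativity \cite{pardon}. Further lower bounds are due to Gromov and Guth, using branched covers \cite{gg}; to Blair, Campisi, Taylor and Tomova, for knots whose bridge number and bridge distance are both large \cite{bctt}; and to Vasudevan, for connected sums with $T_{p,p+1}$ \cite{vas}.

These results leave open which knots have small distortion, even among alternating knots. There Pardon's bound is constant, because Kindred proved that non-trivial alternating knots have representativity 2 \cite{kindred}. The simplest case is that of the torus knots $T_{2,q}$. Pardon expected that $\delta(T_{2,q})\to\infty$, Studer showed that $\delta(T_{2,q})=O(q/\log q)$ \cite{studer}, and the question is recorded as open in \cite{vas}.

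We determine which families of alternating knots have bounded distortion. Two crossings $e,f$ of a knot diagram $D$ are \textbf{interlaced} if the knot passes through them in the cyclic order $e,f,e,f$. Let $m(D)$ be the largest number of crossings interlaced with any one crossing.

\begin{maintheorem}
There is an absolute constant $C$ such that every reduced alternating diagram $D$ of a non-trivial knot $K$ satisfies
\[\big(\log m(D)\big)^{1/C}\ \leq\ \delta(K)\ \leq\ m(D)^C.\]
Hence a family of alternating knots has bounded distortion if and only if $m$ is bounded on their reduced alternating diagrams.
\end{maintheorem}

The standard diagram of $T_{2,q}$ has $m=q-1$, so $\delta(T_{2,q})\to\infty$. In \textsection\ref{S:conclusion} we apply the theorem to two-bridge knots and connected sums, and we exhibit infinitely many prime alternating knots with $m\leq 8$. The two bounds in the theorem are far apart, and we do not determine the rate of growth.

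The upper bound holds for all diagrams, by a construction modeled on the self-similar examples of \cite{gromov78,ohara}. The substance of the theorem is the lower bound. Its geometric input, a refinement of Pardon's method of cutting boxes, is the following lemma. Roughly, an \emph{$N$-system} is a nested family of balls that cuts the knot into tangles of complexity at most $N$, such that the strands in each ball all belong to a single strand of the next larger ball (see \textsection\ref{S:systems}).

\begin{nblemma}
Every knot $K$ has an $N$-system with $N\leq\delta(K)^C$.
\end{nblemma}

We put a checkerboard surface in normal form with respect to such a system. Its Gordon--Litherland form is definite \cite{gl}, a property which Greene used to characterize alternating links \cite{greene}. Each tangle carries a sublattice, and distant tangles carry orthogonal sublattices. Apart from classes that come from parallel sheets of the surface, each sublattice is spanned by short vectors. Bessel's inequality then shows that only boundedly many tangles involve a given crossing, and Poincar\'e duality turns this into a bound on interlacing. Our treatment of the parallel sheets is inspired by Lackenby's parallelity bundles \cite{lackenby}.

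Throughout, $C$ denotes an absolute constant whose value may change from line to line.

\section{Initial setup}\label{S:setup}

\subsection{Checkerboard surfaces and flows}\label{S:flows}
Let $D$ be a reduced alternating diagram of a non-trivial knot $K$, with exterior $E=S^3\setminus\mathrm{int}(\nu K)$. Let $B$ be the black checkerboard surface. It deformation retracts to the \textbf{Tait graph} $G$, whose vertices, edges and faces are the black regions, crossings and white regions of $D$. The graph $G$ has no loops or bridges, and its blocks correspond to the prime summands of $D$. Whatever we prove for $B$ and $G$ also holds for the white surface and the dual graph $G^*$. We use two classical facts.
\begin{itemize}
\item Orient the edges of $G$, and identify $\Lambda=H_1(B;\mathbb{Z})$ with the lattice of integer flows on $G$. The Gordon--Litherland pairing $\mathrm{lk}(x,\tau y)$, where $\tau y$ is the push-off of $y$ to both sides of $B$, equals $\langle x,y\rangle=\sum_e x(e)y(e)$ up to an overall sign \cite{gl}, \cite[\textsection5]{greene}.
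\item The surface $B$ is $\pi_1$-essential: the frontier $\widetilde B$ of its regular neighborhood in $E$ is incompressible and $\partial$-incompressible \cite{aumann,ozawa}.
\end{itemize}
Two edges of $G$ are \textbf{parallel} if they have the same endpoints, and \textbf{in series} if they are parallel in $G^*$. An edge is \textbf{simple} if no other edge is parallel to it.

Crossings in different summands are never interlaced, parallel or in series. Within a summand, these relations do not depend on where the connected sums are performed. We may therefore choose any vertex $o$ of any block, and attach all other summands in a row along one edge of $D$ that borders $o$. We always assume that $D$ has this form. Thus the blocks of $G$ meet only at $o$, and they share an outer face $\Phi_\infty$.

\subsection{Interlacing and homology}
Since $\partial B$ is connected, the intersection form on $Z=H_1(B;\F)$ is nondegenerate. It is the reduction of $\langle\,,\rangle$ mod 2. For a crossing $e$, let $z_e\in Z$ be the unique class with $z_e\cdot z=z(e)$ for all $z\in Z$. The following is well known; compare \cite{rr}.

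\begin{prop}\label{P:ze}
An edge $f\neq e$ lies in $z_e$ if and only if $e$ and $f$ are interlaced. Every crossing is a simple edge of $G$ or of $G^*$.
\end{prop}
\begin{proof}
The class $z_e$ is represented by the vertical arc of $B$ at $e$, closed up by an arc of $K$. This loop runs over the band at $f$ once for each passage of that arc of $K$ through $f$. This proves the first claim.

If $e$ lay in both a two-edge cycle and a two-edge cut, these would coincide, since cycles meet cuts evenly. This cycle would be orthogonal to all of $Z$, which is impossible.
\end{proof}

\subsection{The exterior of $B$}\label{S:M}
Let $\nu B$ be a regular neighborhood of $B$ that contains $\nu K$, and let $M=S^3\setminus\mathrm{int}(\nu B)$. Then $\partial M$ is the union of $\widetilde B$ and an annulus in $\partial E$. Reflection in $B$ gives an involution $\iota$ of $\partial M$, with quotient map $\pi:\partial M\to B$. Every $\lambda\in H_1(\partial M;\R)$ satisfies $\tau\pi\lambda=\lambda+\iota\lambda$. If $\lambda$ bounds a chain in $M$, we can use that chain to compute $\mathrm{lk}(\pi\lambda,\tau\pi\lambda)$. Since $\lambda\cdot\lambda=0$, this gives
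\begin{equation}\label{E:norm}
|\pi\lambda|^2=|\lambda\cdot\iota\lambda|,
\end{equation}
where the dot is the intersection number on $\partial M$.

The white faces cut $M$ into two balls. Hence the free homotopy class of a loop in $M$ is given by the reduced cyclic word of the faces that it crosses, each marked up or down. A loop in $\widetilde B$ follows a closed walk in $G$, passing alternately above and below the vertices. It crosses one face each time it traverses an edge. Because $D$ is alternating, the following rule holds, possibly after mirroring $D$.
\begin{itemize}
\item[$(*)$] Stand at either end of the edge, on the same side of $B$ as the loop, and look along the edge. The face crossed is the one on the right.
\end{itemize}

\subsection{Systems of balls}\label{S:systems}
Let $\T$ be a finite rooted tree. Assign $S^3$ to the root, and to every other vertex $v$ a PL ball with boundary transverse to $K$. Denote these sets by $Y_v$, and require the balls of the children of $v$ to be disjoint and to lie in the interior of $Y_v$. The \textbf{piece} $X_v$ is $Y_v$ minus the interiors of these balls. For a subtree $\mathcal C$, write $X_{\mathcal C}$ for the union of its pieces, which is a punctured 3-sphere. Let $\hX_v$ be the union of the pieces within distance 3 of $v$. The balls form an \textbf{$N$-system} if:
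\begin{enumerate}
\item[(S1)] Whenever $w$ is a child of $v$, the set $K\cap Y_w$ lies in a single component of $K\cap Y_v$.
\item[(S2)] Every ball of radius 7 in $\T$ has at most $N$ vertices.
\item[(S3)] The spheres $\partial Y_v$ meet $\partial E$ in a nonempty set of meridians, and meet $E$ in subcomplexes of a triangulation. Each $\hX_v$ either contains at most $N$ tetrahedra, or lies in a ball inside some tubular neighborhood of $K$.
\end{enumerate}
Condition (S1) will be used only through the next proposition.

\begin{prop}\label{P:reroute}
Suppose that $B$ is transverse to the spheres. Let $\mathcal C$ be a subtree, and let $\mathcal C^+$ be its 2-neighborhood in $\T$. Every mod 2 chain $\alpha\subset K$ with boundary in $X_{\mathcal C}$ is homologous in $B$, rel boundary, to a chain in $B\cap X_{\mathcal C^+}$.
\end{prop}
\begin{proof}
Let $Y$ be a complementary ball of $X_{\mathcal C^+}$, and let $v$ be the vertex of $\mathcal C$ nearest the root. Either $Y=Y_w$ and the parent ball of $Y_w$ misses $X_{\mathcal C}$, or $Y$ lies outside the parent ball of $Y_v$. In both cases (S1) implies that $K\cap Y$ lies in one component of $K\setminus X_{\mathcal C}$. So $\alpha$ contains all of $K\cap Y$ or none of it. Add $\partial(B\cap Y)$ to $\alpha$ for each $Y$ of the first kind.
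\end{proof}

\section{Technical tools}\label{S:tools}

In \textsection\ref{S:calm}--\ref{S:boxes}, $\gamma$ is a closed curve of length $L$ and distortion at most $\delta$, where $\delta\geq2$. Parametrize it periodically by arclength, and put $\varepsilon=1/(10\delta)$.

\subsection{Calm points}\label{S:calm}
Call a range of scales $[a,b]$ \textbf{straight} at $\gamma(p)$ if there is a vector $\mathbf t$ such that
\begin{equation}\label{E:straight}
|\gamma(p+r)-\gamma(p)-r\mathbf t|\leq\varepsilon|r|+a\qquad\text{for all }|r|\leq b.
\end{equation}
Call $\gamma(p)$ \textbf{$(\ell,k)$-calm} if $[0,\ell]$ can be divided into at most $k$ intervals $[a,b]$, each of which is straight or has $b\leq2a$. Such a point is also $(\ell',k)$-calm for every $\ell'<\ell$. A plane is \textbf{transverse} to $\gamma$ at a point if $\gamma'$ exists there and is not parallel to the plane.

\begin{lemma}\label{L:planes}
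There is a number $k\leq\delta^C$ with the following property. Let $P\subset\gamma$ have diameter at most $\ell$, let $x_i$ be a coordinate of $\R^3$, and let $J$ be an interval of length at least $\ell/(1000\delta)$. Then, for a positive measure set of $c\in J$, the plane $x_i=c$ meets $P$ transversally in at most $k$ points, all of them $(\ell,k)$-calm.
\end{lemma}
\begin{proof}
We have $P\subset\gamma(I)$ for an interval $I$ of length $2\delta\ell$. Let $f$ equal $\gamma'$ on the $\ell$-neighborhood of $I$ and vanish elsewhere, and put $\mathbf t_p(r)=\frac1r\int_0^rf(p+s)\,ds$. Define
\[V_\pm(p)^3=\sup_{0<r_0<r_1<\cdots}\sum_j|\mathbf t_p(\pm r_{j+1})-\mathbf t_p(\pm r_j)|^3,\qquad
S(p)^2=\int_0^\infty|\mathbf t_p(r)-\mathbf t_p(-r)|^2\,\frac{dr}r.\]
Bourgain's variation inequality \cite[\textsection3]{bourgain} states that $\|V_\pm\|_2\leq C\|f\|_2$, and Plancherel's theorem gives $\|S\|_2\leq C\|f\|_2$. Hence $V_\pm(p)$ and $S(p)$ are at most $C\delta$, except on a set of measure $|J|/3$.

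Let $p\in I$ lie outside this set. The bound on $V_\pm$ lets us divide $[0,\ell]$ into at most $\delta^C$ intervals $[a,b]$, on each of which $\mathbf t_p(r)$ and $\mathbf t_p(-r)$ vary by at most $\varepsilon/4$. If these two vectors stay $\varepsilon/4$ apart on $[a,b]$, then the bound on $S$ gives $\log(b/a)\leq\delta^C$, and we subdivide $[a,b]$ into intervals of ratio at most 2. Otherwise all of the vectors $\mathbf t_p(\pm r)$ with $a<r\leq b$ lie within $\varepsilon$ of one of them, so $[2a,b]$ is straight if it is nonempty. Thus $\gamma(p)$ is $(\ell,\delta^C)$-calm.

The function $x_i\circ\gamma$ is 1-Lipschitz, so the exceptional set rules out at most a third of $J$. By the area formula, almost every plane is transverse, and at most a third of the planes meet $\gamma(I)$ in more than $3|I|/|J|$ points.
\end{proof}

\subsection{Good boxes}\label{S:boxes}
Fix this $k$. An axis-parallel box $Q$, of any proportions, is \textbf{good} if $\gamma$ meets each face transversally in at most $k$ points, all interior to the face and all $(\mathrm{diam}\,Q,k+1)$-calm. Call these points \textbf{punctures}. Each new cutting plane below is chosen to differ from the earlier planes and to miss the earlier punctures. With this convention, an intersection of good boxes that meets $\gamma$ is again good.

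\begin{lemma}\label{L:boxes}
Let $Q$ be a good box of diameter at most $L$. Then $\gamma\cap Q$ is covered by at most $\delta^C$ good boxes $R\subset Q$ with disjoint interiors, such that $\mathrm{diam}\,R\leq\frac12\mathrm{diam}\,Q$ and each $\gamma\cap R$ lies in a single component of $\gamma\cap Q$.
\end{lemma}
\begin{proof}
If $Q$ has no punctures, cut it by a grid of planes from Lemma \ref{L:planes}. Otherwise fix a puncture $\gamma(p)$, and take it as the origin. Say that a box \emph{avoids} $p$ if no shortest subarc of $\gamma$ between two points of the box contains $\gamma(p)$ in its interior. We first cover $\gamma\cap Q$ by boxes that avoid $p$. We keep track of a good box $R\ni\gamma(p)$ that remains to be covered, and of a bound $\ell$ on its diameter. Initially $R=Q$ and $\ell=\mathrm{diam}\,Q$. There are two moves.

\emph{The grid move.} Using Lemma \ref{L:planes}, cut $R$ into at most $C\delta^3$ good boxes with sides at most $\ell/(100\delta)$. Those that meet the cube $[-\ell/10,\ell/10]^3$ together form the new box $R$, and we replace $\ell$ by $\ell/2$. The other boxes avoid $p$, since any two points of $\gamma$ in one of them are joined by an arc of length at most $\ell/50$.

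\emph{The jump move.} Suppose that $[a,b]$ is straight at $\gamma(p)$, and that
\[0<200\delta a\leq\ell\leq b/(2\delta).\]
Taking $r=10\delta a$ in \eqref{E:straight} and using the distortion bound, we find that $|\mathbf t|\geq0.8/\delta$. So some coordinate $x_i$, after a change of sign if necessary, satisfies
\[\mathrm{sign}(r)\,x_i(\gamma(p+r))\geq\frac{|r|}{3\delta}-a\qquad\text{for }0<|r|\leq b.\]
All shortest arcs between points of $\gamma\cap R$ lie in this range of parameters. On this range, $x_i>a$ forces $r>0$, and $x_i<-a$ forces $r<0$, while $|x_i|\leq2a$ forces $|r|\leq9\delta a$.

Apply Lemma \ref{L:planes} at scale $100\delta a$ to cut $R$ by planes $x_i=c_\pm$, with $\pm c_\pm\in(a,2a)$. The two outer boxes avoid $p$. They are also good. Indeed, each new puncture is $(100\delta a,k)$-calm, and subtracting two instances of \eqref{E:straight} shows that $[100\delta a,\ell]$ is straight there. The new box $R$ is the intersection of the middle box with $[-10\delta a,10\delta a]^3$, whose additional faces miss $\gamma$. We replace $\ell$ by $100\delta a$.

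Begin with a grid move, and then work down through the at most $k+1$ intervals which show that $\gamma(p)$ is calm. For each such interval $[a,b]$, we can pass from $\ell\leq200\delta b$ to $\ell\leq200\delta a$ with at most $C\log\delta$ grid moves and at most one jump. The last interval $[0,b]$ is straight, so a final jump makes $R$ as small as we please. Since $\gamma$ crosses $\partial Q$ transversally at $\gamma(p)$, this last box also avoids $p$. We have used at most $\delta^C$ boxes.

Now do this for each of the at most $6k$ punctures of $Q$. Take the common refinement, and discard the boxes that miss $\gamma$. All of the faces together cut $\gamma$ into at most $\delta^C$ arcs, so at most $\delta^C$ boxes remain. A shortest arc between two interior points of one of these boxes misses the punctures of $Q$, and so stays in $Q$.
\end{proof}

\subsection{Mean geodesics}\label{S:geodesics}
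Let $\Gamma$ be a finite graph in an oriented surface. At each vertex, list the half-edges in counterclockwise order, starting anywhere. For a 1-chain $\alpha$, write $\alpha_i$ for its outflow along the $i$th half-edge. The antisymmetric form
\[\omega(\alpha,\beta)=\frac12\sum_{\text{vertices}}\ \sum_{i<j}(\alpha_i\beta_j-\alpha_j\beta_i)\]
restricts to the intersection number on cycles. If $\alpha$ and $\beta$ are simple paths, then only their common vertices contribute, each by a bounded amount.

A \textbf{mean geodesic} of a subgraph $H\subset\Gamma$ is the real 1-chain obtained by averaging all shortest paths in $H$ from one given vertex to another. Two shortest paths may cross many times, but these crossings cancel on average. The proof is a path-switching argument in the style of \cite{gv}.

\begin{lemma}\label{L:mean}
Any two mean geodesics $\alpha,\beta$ of the same subgraph satisfy $|\omega(\alpha,\beta)|\leq C$.
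\end{lemma}
\begin{proof}
Let $P$ and $P'$ be paths occurring in the two averages, and suppose that they meet. Both are shortest paths, so they visit their common vertices in the same order or in opposite orders. Let $\mu\subset P$ and $\mu'\subset P'$ be the subpaths between the two extreme common vertices, oriented alike. Then $\omega(P,P')$ differs from $\pm\omega(\mu,\mu')$ by at most $C$, where the sign records whether the orders agree. Exchanging $\mu$ and $\mu'$ is an involution on the set of such pairs $(P,P')$. It preserves the sign and negates $\omega(\mu,\mu')$.
\end{proof}

\section{Consequences of normality and alternatingness}\label{S:consequences}

Fix an $N$-system for $K$. Position $B$ so that it meets each of the meridians in (S3) exactly once. Since $B$ is incompressible and $\partial$-incompressible, we can isotope $B\cap E$ to a normal surface without increasing its intersection with any edge \cite[Chapter 3]{matveev}. It then still meets each of these meridians once, and we extend it radially across $\nu K$.

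Let $\Lambda_v\subset\Lambda$ be the image of $H_1(B\cap\hX_v)$, and let $Z_v\subset Z$ be its reduction mod 2. If $v$ and $w$ are at distance at least 8 in $\T$, then a sphere separates $\hX_v$ from $\hX_w$. Linking numbers across this sphere vanish, so
\begin{equation}\label{E:perp}
\Lambda_v\perp\Lambda_w.
\end{equation}

Suppose that $\hX_v$ lies in a ball inside a tubular neighborhood of $K$. Then every loop in $\hX_v\setminus K$ is homotopic in $S^3\setminus K$ to a power of the meridian. As $B$ is $\pi_1$-essential and has non-meridional slope, no nonzero power of the meridian can be homotoped off $B$. But the square of any loop in $B$ can be. Hence every loop in $B\cap\hX_v$ is null-homotopic in $B$, and $\Lambda_v=0$. We may therefore restrict attention to those $\hX_v$ with at most $N$ tetrahedra.

\subsection{Walls and short vectors}\label{S:walls}
The surface $B$ cuts the edges of the triangulation of $\hX_v\cap E$ into \textbf{segments}. It cuts each triangle into \textbf{rectangles}, which lie between adjacent parallel normal arcs, and at most four \textbf{special polygons}. Regard all of these as lying in $M$. There are at most $CN$ special polygons, but we have no bound on the number of rectangles.

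Let $\Gamma\subset\partial M$ be the graph formed by the normal arcs of $\widetilde B\cap\hX_v$, together with one edge for each meridian of (S3) in $\hX_v$, cut open along $B$. We may choose $\iota$ to preserve $\Gamma$. Let $H\subset\Gamma$ consist of the normal arcs that are sides of rectangles. It contains all but $CN$ of the edges of $\Gamma$. Passing to the opposite side of each rectangle defines an automorphism $\psi$ of $H$.

The \textbf{wall} over a path $P$ in $H$ is the sum of the rectangles along $P$, oriented so that its boundary is $P-\psi P$ plus two end segments. If $P$ is a loop, we call the wall \textbf{closed}, and we call $\pi(P-\psi P)\in\Lambda_v$ its \textbf{class}. Let $U_v\subset\Lambda_v\otimes\R$ be the real span of the classes of closed walls.

\begin{prop}\label{P:short}
There is a number $A\leq e^{CN}$ such that, for each $v$, the space $\Lambda_v\otimes\R$ is spanned by $U_v$ and at most $A$ vectors $x_j\in\Lambda_v$, where each coset $x_j+U_v$ contains a vector $\bar x_j$ with $|\bar x_j|^2\leq A$.
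\end{prop}
\begin{proof}
Since $H_1(\hX_v)=0$, excision shows that every $x\in\Lambda_v$ has the form $\pi(\partial F)$, where $F$ is an integer combination of rectangles and special polygons with $\partial F\subset\partial M$. The meridians cut the annulus $\partial M\cap\partial E$ into disks. After adding to $F$ some 2-cells from these disks, we may assume that $\partial F\subset\Gamma$. Conversely, every such $F$ gives an element of $\Lambda_v$.

Call a segment \emph{marked} if it is a side of a special polygon. This includes all segments on the meridians. At an unmarked segment, the coefficients in $F$ of the adjacent rectangles cancel, so we can pair off their oriented copies. This writes the rectangles of $F$ as a sum of closed walls and walls between marked segments. For each pair of endpoints of marked segments that are connected in $H$, choose one shortest path between them, and call its wall \emph{standard}. Modulo closed walls, $F$ is a combination of special polygons and standard walls.

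For such combinations, the condition $\partial F\subset\Gamma$ is a system of at most $CN$ linear equations in at most $CN^2$ unknowns. There is one equation for each marked segment not on a meridian, and each column of the matrix has $\ell^1$-norm at most 3. By Cramer's rule and Hadamard's inequality, the solution space has a basis of integer vectors $F_j$ with $\ell^1$-norm at most $e^{CN}$. The classes $x_j=\pi(\partial F_j)$, together with $U_v$, span $\Lambda_v\otimes\R$.

In $F_j$, replace each standard wall by the average of the walls over all shortest paths in $H$ with the same endpoints. This changes $F_j$ by a real combination of closed walls. Let $\lambda$ be the boundary of the resulting chain, and put $\bar x_j=\pi\lambda$. Then $\lambda$ is a combination of single edges and mean geodesics of $H$, with coefficients of total size at most $e^{CN}$.

Now let $H'=H\cap\iota H$. Group the shortest paths in $H$ between two given vertices according to which edges outside $H'$ they use. Within a group, the subpaths between these edges vary independently over all shortest paths of $H'$ with the prescribed endpoints. So a mean geodesic of $H$ is an average of sums of at most $CN$ single edges and mean geodesics of $H'$. Since $\iota$ preserves $H'$, both $\lambda$ and $\iota\lambda$ are combinations of single edges and mean geodesics of $H'$, with coefficients of total size at most $e^{CN}$. Lemma \ref{L:mean} and \eqref{E:norm} give $|\bar x_j|^2=|\omega(\lambda,\iota\lambda)|\leq e^{CN}$.
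\end{proof}

\subsection{Closed walls in an alternating diagram}\label{S:closed}
We next describe the classes of closed walls. The last step of the proof is a right-veering argument, in the spirit of \cite{hkm}.

\begin{lemma}\label{L:walls}
Let $\xi$ be the class of a closed wall in $\hX_v$.
\begin{enumerate}
\item The flow $\xi$ vanishes on every simple edge.
\item If $c$ is a parallel class of edges not incident to $o$, then the restriction of $\xi$ to $c$ lies in $\Lambda_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\xi=\pi\sigma-\pi\sigma'$, where $\sigma$ and $\sigma'$ are loops in $\widetilde B\cap\hX_v$ that are freely homotopic in $M$. Tighten them in $\widetilde B$ to closed walks without backtracking. We may assume that these are different walks in $G$, since otherwise $\xi=0$.

\emph{Step 1: Aligning the walks.}
By $(*)$, consecutive edges of a walk cross the faces in distinct corners at their common vertex. Within a block, distinct corners at a vertex belong to distinct faces. So the only cancellation in the word of a walk is that of two letters $\Phi_\infty$ at a change of block, and no further cancellation follows.

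There are therefore two cases. Either both walks stay in one block and spell the same cyclic word, or they break into corresponding \emph{excursions} (maximal subwalks in one block) that spell the same word apart from a first or last letter $\Phi_\infty$. In the second case, at each end of an excursion exactly one of the walks has this \emph{extra} letter. Otherwise both walks would be at the same vertex at the same place in the word, and they would coincide.

Work within one block. Let $\Phi_s$ be the $s$th common letter. Say that $\sigma$ crosses it along the edge $e_s$ from $u_{s-1}$ to $u_s$, and $\sigma'$ along the edge $e_s'$ from $u_{s-1}'$ to $u_s'$. These edges run in the same direction around $\partial\Phi_s$. The vertices $u_s$ and $u_s'$ are distinct, and both lie on $\Phi_s$ and on $\Phi_{s+1}$. This remains true at the ends of an excursion, where we take the adjacent face to be $\Phi_\infty$; there the two vertices are the endpoints of the extra edge.

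\emph{Step 2: We may assume that $u_{s-1}$ and $u_{s-1}'$ are always adjacent on $\partial\Phi_s$.}
Suppose that this fails for some $s$. Then the circle through these two vertices and the faces $\Phi_{s-1},\Phi_s$ separates $u_s$ from $u_s'$. Hence no edge joins $u_s$ to $u_s'$, and $\Phi_{s+1}=\Phi_{s-1}$. The same then holds at all later steps, so we never reach the end of an excursion. Thus both walks stay in one block, and their word alternates between two faces. Each walk visits the common vertices of these two faces one at a time, in cyclic order. So $u_s'=u_{s+j}$ for some fixed $j$, and $j$ is odd because the walks differ. Shifting the indices of $\sigma'$ by an even number makes $j=1$, as required.

\emph{Step 3: Meetings.}
If $\Phi_s$ is a bigon, the walks exchange vertices at step $s$. If not, one walk arrives at the vertex that the other leaves, and we say that they \emph{meet} at this vertex. They also meet at $o$ whenever they change block. Between two consecutive meetings, the pair $\{u_s,u_s'\}$ is constant, and both walks use only edges that join this pair. So we obtain a loop $\rho$, supported on one parallel class, by following $\sigma$ from one meeting to the next and returning along $\sigma'$. The sum of these loops is $\xi$. (If there are no meetings, then $\xi$ itself is supported on one parallel class, and both claims hold.) This proves (1).

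\emph{Step 4: At a meeting at a vertex $w\neq o$, the walks cross.}
By this we mean that, in the universal cover of $B$, the lifts of the two walks through a common lift of the meeting have linked endpoints. By symmetry, suppose that $\sigma$ arrives at $w$ along $e_s$ and $\sigma'$ leaves along $e_s'$. The two walks pass $w$ on opposite sides of $B$. View $w$ from the side of $\sigma$, with $e_s$ to the west, $e_s'$ to the east, and $\Phi_s$ to the north. Order the edges and corners at $w$ clockwise, from east through south to west.

By $(*)$, the corner of $\Phi_{s+1}$ immediately follows $e_{s+1}$, and the corner of $\Phi_{s-1}$ immediately precedes $e_{s-1}'$. The face $\Phi_{s+1}$ contains the eastern neighbor $u_s'$ of $w$, and $\Phi_{s-1}$ contains the western neighbor $u_{s-1}$. These neighbors are distinct, since $\Phi_s$ is not a bigon. By planarity, the corner of $\Phi_{s+1}$ cannot come after the corner of $\Phi_{s-1}$. Therefore
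\begin{equation}\label{E:order}
e_s'\ \leq\ e_{s+1}\ <\ e_{s-1}'\ \leq\ e_s.
\end{equation}

Suppose that $e_s'=e_{s+1}$. Then the walks run together for a while, on opposite sides of $B$, with one of them a step ahead. Consider what happens after a common edge $f$. If the leader stays in the block, its next edge crosses the face that the follower crossed along $f$. By $(*)$, the leader then turns at least as far to the right as the follower, as seen from the leader's side. If the leader changes block, so does the follower. The walk with the extra letter then takes the rightmost edge of the new block, as seen from its own side, and becomes the leader.

So when the walks separate, one of them is to the right of the other as seen from its own side. Because they are on opposite sides, this means in either case that $\sigma$ is to the right of $\sigma'$ as seen from the side of $\sigma$. The same argument, with both walks reversed, applies if $e_{s-1}'=e_s$. Thus the four ends always occur in the order \eqref{E:order}, which alternates between $\sigma'$ and $\sigma$.

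Finally, let $\rho$ be one of the loops of Step 3 that is supported on $c$. Its two meetings are not at $o$. Fix a lift of $\sigma$. The two meetings give two lifts of $\sigma'$ that cross it, and these differ by a deck transformation whose homology class is $\pm\rho$. Linking of endpoints is preserved by homotopy, so the corresponding lifts of the original loops also intersect. All three lifts therefore lie in one component of the preimage of $B\cap\hX_v$. The deck transformation preserves this component, so $\rho\in\Lambda_v$. Summing over these loops proves (2).
\end{proof}

\subsection{Local duality}\label{S:duality}

\begin{lemma}\label{L:generate}
For every subtree $\mathcal C$, the image of $H_1(B\cap X_{\mathcal C};\F)$ in $Z$ is contained in $\sum_{v\in\mathcal C}Z_v$. In particular, $Z=\sum_vZ_v$.
\end{lemma}
\begin{proof}
Let $z$ be a cycle in $B\cap X_{\mathcal C}$, and let $\partial Y_w$ be a sphere in the interior of $X_{\mathcal C}$. A closed curve of $B\cap\partial Y_w$ has self-linking zero, since its push-off along $B$ misses the sphere. By definiteness it is null-homologous in $B$, so it meets $z$ an even number of times. Hence $z$ also meets the union of the arcs of $B\cap\partial Y_w$ an even number of times.

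The points of $z\cap\partial Y_w$ thus bound a chain in $(B\cap\partial Y_w)\cup K$. By Proposition \ref{P:reroute}, they also bound a chain in $B$ that lies in the pieces within distance 2 of $w$. Adding two copies of this chain to $z$, for each such $w$, writes $z$ as a sum of cycles in the sets $B\cap\hX_v$ with $v\in\mathcal C$.
\end{proof}

For an edge $e$, let $\T_e$ be the set of vertices $v$ for which some $x\in\Lambda_v$ has $x(e)\neq0$.

\begin{lemma}\label{L:dual}
The class $z_e$ lies in the sum of the spaces $Z_v$ with $v$ within distance 2 of $\T_e$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:generate}, the cohomology class $z\mapsto z(e)$ vanishes on $B\cap X_{\mathcal C}$ for each component $\mathcal C$ of $\T\setminus\T_e$. By Lefschetz duality, it is therefore given by intersection with a sum of relative cycles in the pairs $(B\cap X_{\mathcal C},K\cap X_{\mathcal C})$, where $\mathcal C$ now ranges over the components of $\T_e$. Close up each relative cycle by a chain in $K$. This does not change its intersections with interior cycles, so the resulting classes sum to $z_e$. Now apply Proposition \ref{P:reroute} and Lemma \ref{L:generate} to each of them.
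\end{proof}

\section{Main results}\label{S:main}

\begin{nblemma}
Every knot $K$ has an $N$-system with $N\leq\delta(K)^C$.
\end{nblemma}
\begin{proof}
Choose a representative $\gamma$ with distortion at most $\delta=2\delta(K)$. Since $\delta(K)\geq\pi/2$ \cite{gromov83}, it suffices to obtain $N\leq\delta^C$. Start with a box of diameter at most $L$ that contains $\gamma$ in its interior, and apply Lemma \ref{L:boxes} repeatedly, for $n$ generations. This gives a tree of boxes in which each vertex has at most $\delta^C$ children. Take $n$ so large that the boxes of generation $n-6$ lie in the interior of a fixed tubular neighborhood of the tame knot $\gamma$.

We pass to the PL category as in \cite[\textsection2.3--2.4]{pardon}. There is a homeomorphism of $S^3$, PL away from $\gamma$, that carries $\gamma$ to a PL knot. The images of the faces are PL except at finitely many punctures. Pardon's straightening lemma replaces an arbitrarily small disk around each puncture by a PL disk that crosses the knot once, transversally. The modified faces still bound balls, nested as before. So, up to homeomorphism, we may assume that the knot is polygonal and crosses the faces of the original boxes at the same points and in the same order.

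Replace the root box by $S^3$, and shrink all other boxes slightly, children more than their parents. Conditions (S1) and (S2) now hold. A piece that is not a leaf is bounded by at most $\delta^C$ boxes, and it meets the knot in at most $\delta^C$ short straight segments. Cut it into convex cells, using the planes of the faces and two planes through each segment. (For the root, do this inside the original box, and add the outside as one more cell.) Overlay the two subdivisions on each sphere, subdivide barycentrically, and remove a regular neighborhood of the knot. This uses at most $\delta^C$ tetrahedra in each such piece. Extend the triangulation over the leaves in any way. If $\hX_v$ contains a leaf, then it lies in a ball of generation $n-6$. So (S3) holds.
\end{proof}

\begin{maintheorem}
Every reduced alternating diagram $D$ of a non-trivial knot $K$ satisfies $(\log m(D))^{1/C}\leq\delta(K)\leq m(D)^C$.
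\end{maintheorem}

\begin{proof}[Proof of the lower bound]
Take an $N$-system with $N\leq\delta(K)^C$, and use the notation of \textsection\ref{S:consequences}. By Lemma \ref{L:walls}(1), each vector $\bar x_j$ of Proposition \ref{P:short} agrees with the integer vector $x_j$ on the simple edges. This has two consequences.
\begin{enumerate}
\item[(a)] For each $v$, at most $A^2$ simple edges lie in the support of $\Lambda_v$.
\item[(b)] Every series class, and every parallel class, has at most $A$ edges.
\end{enumerate}
The first is immediate. For the second, let $f$ be in series with another edge. Then $f$ is simple by Proposition \ref{P:ze}. Since $f$ is not a bridge, Lemma \ref{L:generate} places it in the support of some $\Lambda_v$. So $|\bar x_j(f)|\geq1$ for some $v$ and $j$. A flow has the same absolute value on all edges of a series class, so this class has at most $|\bar x_j|^2\leq A$ edges. The same argument for the white surface bounds the parallel classes.

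Now fix a crossing $e$. We bound the number of simple edges interlaced with it. There are none if the block of $e$ has only two vertices. Otherwise, as in \textsection\ref{S:flows}, we may arrange that $o$ is not an endpoint of $e$. Let $c$ be the parallel class of $e$. Consider a set of vertices $v\in\T_e$ at pairwise distances at least 8. By \eqref{E:perp}, their lattices $\Lambda_v$ are pairwise orthogonal. These vertices are of two kinds.
\begin{itemize}
\item Some vector in $U_v$ is nonzero at $e$. By Lemma \ref{L:walls}(2), $\Lambda_v$ then contains a nonzero vector supported on $c$. By orthogonality and (b), there are at most $A$ such vertices.
\item All of $U_v$ vanishes at $e$. Then $\Lambda_v\otimes\R$ contains a vector $\bar x$ with $|\bar x(e)|\geq1$ and $|\bar x|^2\leq A$. Bessel's inequality gives $\sum_v\bar x(e)^2/|\bar x|^2\leq1$, so again there are at most $A$ such vertices.
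\end{itemize}
By (S2), it follows that $|\T_e|\leq2AN$, and that at most $2AN^2$ vertices lie within distance 2 of $\T_e$. By Lemma \ref{L:dual} and (a), the cycle $z_e$ contains at most $2A^3N^2$ simple edges of $G$. The same bound holds for $G^*$. Proposition \ref{P:ze} now gives
\[m(D)\leq4A^3N^2\leq\exp\big(\delta(K)^C\big).\qedhere\]
\end{proof}

\begin{proof}[Proof of the upper bound]
Let $m=m(D)$, which is at least 2. We find nested disks for $D$, and then draw them at geometrically decreasing scales.

Read the crossings along $K$ from a base point, to get a word in which each letter occurs twice. Call a letter of a subword $I$ \emph{open} if its other occurrence lies outside $I$. The \emph{children} of $I$ are the maximal subwords left after deleting its open letters; if there are no open letters, delete the first letter instead. Starting from the whole word, this defines a tree of subwords.

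Each of these subwords $J$ has at most $2m$ open letters. If its parent has no open letters, then $J$ has just one. Otherwise each open letter of $J$ recurs in a sibling of $J$, and so is interlaced with one of the at most two deleted letters adjacent to $J$.

Deleting the open letters of $I$ leaves at most $2m+1$ paths in $D$. Let $D_I$ be their union. For a component $\Theta$ of $D_I$, the set $D\setminus\Theta$ is connected, because the arc of $K$ complementary to $I$ passes through every open crossing. So $D\setminus\Theta$ lies in a single face of $\Theta$. Filling in the other faces and thickening gives a disk whose boundary meets $D$ at most $4m+2$ times. If children are thickened less than their parents, these disks are nested or disjoint. Each disk has $O(m^2)$ child disks, and $O(m^2)$ crossings outside them. Moreover, the strands in a child disk all lie on a single strand of its parent, since each child of $I$ is a path in $D_I$. Add a root disk that contains all of $D$.

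Consider one disk minus its children. Collapsing its boundary circles to points gives a plane graph of size $O(m^3)$. After subdividing and triangulating, this graph has a straight-line drawing on a grid of polynomial size \cite{fpp}. Reopen the collapsed points into small round holes, and apply a M\"obius transformation that takes the outer circle to the unit circle. In collars of the circles, adjust the strands so that they arrive radially at equally spaced points. Lift the overpasses slightly out of the plane. Each of these operations loses only a polynomial factor in $m$. Finally, glue the resulting tangles together by similarities, to obtain a curve of type $K$.

Thus there is a number $\mu\leq m^C$ such that the following holds whenever a disk is rescaled to radius 1.
\begin{itemize}
\item Its children have radii at least $1/\mu$, with sum at most $1/2$, and they lie at least $1/\mu$ from its boundary.
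\item The part of the curve in the disk and outside its children has length at most $\mu$.
\item Two points of the curve in the disk and outside its grandchildren, at distance $d\leq1/\mu$, are joined by a subarc of length at most $\mu d$.
\end{itemize}
In particular, a disk of radius $r$ contains length at most $2\mu r$. Given points $p,q$ of the curve, let $r$ be the radius of the smallest disk containing both. If $|p-q|<r/\mu^2$, then neither point lies in a grandchild, so $d_\gamma(p,q)\leq\mu|p-q|$. Otherwise, join $p$ to $q$ within the parent disk (or within the root), to get $d_\gamma(p,q)\leq2\mu^2r\leq2\mu^4|p-q|$.
\end{proof}

\section{Conclusion}\label{S:conclusion}

Suppose that a reduced diagram $D$ has $n$ crossings and $b$ local maxima, so that it is a union of $2b$ monotone arcs. Some two of these arcs cross $t\geq n/(2b^2)$ times. If the two arcs are oriented alike, these $t$ crossings are pairwise interlaced. If not, they are nested, and any crossing interlaced with the middle one is interlaced with at least half of them. Hence $m(D)\geq n/(4b^2)$. So only finitely many two-bridge knots have distortion below a given bound, and the same is true of closed alternating braids on a fixed number of strands.

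On the other hand, there are infinitely many prime alternating knots with $m\leq8$. Given a crossing $a$, push a finger from just before $a$, across the transverse strand, so that it clasps the original strand just after $a$. This replaces one occurrence of $a$ by $b\,c\,d\,e\,a\,d\,c$, and the other by $b\,e\,a$ or its reverse. Start from the trefoil, always apply the move to the newest crossing $c$, and make the result alternating. The graph of interlaced pairs remains connected, with degrees at most 8. So the diagrams are reduced and prime, and hence the knots are prime \cite{menasco}. They are distinct, since reduced alternating diagrams realize the crossing number.

Since $m(D_1\#D_2)=\max\{m(D_1),m(D_2)\}$, alternating knots satisfy $\delta(K_1)\leq\exp(\delta(K_1\#K_2)^C)$. Also, the curve constructed in \textsection\ref{S:main} can be taken to be polygonal. So on alternating knots the distortion is bounded exactly when its polygonal version is; Pardon asked whether the two are always equal \cite{pardon}.

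The only exponential loss in the proof comes from Cramer's rule, in Proposition \ref{P:short}. We expect that $\delta(K)\geq m(D)^{c}$ for some absolute $c>0$, but we have not proved this. By Studer's examples, such an exponent would have to be less than 1.

\begin{thebibliography}{99}
\bibitem{aumann} R. Aumann, \emph{Asphericity of alternating knots}, Ann. of Math. 64 (1956).
\bibitem{bctt} R. Blair, M. Campisi, S. Taylor, M. Tomova, \emph{Distortion and the bridge distance of knots}, J. Topol. 13 (2020).
\bibitem{bourgain} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).
\bibitem{fpp} H. de Fraysseix, J. Pach, R. Pollack, \emph{How to draw a planar graph on a grid}, Combinatorica 10 (1990).
\bibitem{gv} I. Gessel, G. Viennot, \emph{Binomial determinants, paths, and hook length formulae}, Adv. Math. 58 (1985).
\bibitem{gl} C. Gordon, R. Litherland, \emph{On the signature of a link}, Invent. Math. 47 (1978).
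\bibitem{greene} J. Greene, \emph{Alternating links and definite surfaces}, Duke Math. J. 166 (2017).
\bibitem{gromov78} M. Gromov, \emph{Homotopical effects of dilatation}, J. Differential Geom. 13 (1978).
\bibitem{gromov83} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).
\bibitem{gg} M. Gromov, L. Guth, \emph{Generalizations of the Kolmogorov--Barzdin embedding estimates}, Duke Math. J. 161 (2012).
\bibitem{hkm} K. Honda, W. Kazez, G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).
\bibitem{kindred} T. Kindred, \emph{Alternating links have representativity 2}, Algebr. Geom. Topol. 18 (2018); arXiv:1703.03393.
\bibitem{lackenby} M. Lackenby, \emph{The crossing number of composite knots}, J. Topol. 2 (2009).
\bibitem{matveev} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, Springer, 2003.
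\bibitem{menasco} W. Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology 23 (1984).
\bibitem{ohara} J. O'Hara, \emph{Family of energy functionals of knots}, Topology Appl. 48 (1992).
\bibitem{ozawa} M. Ozawa, \emph{Essential state surfaces for knots and links}, J. Aust. Math. Soc. 91 (2011).
\bibitem{pardon} J. Pardon, \emph{On the distortion of knots on embedded surfaces}, Ann. of Math. 174 (2011).
\bibitem{rr} P. Rosenstiehl, R. Read, \emph{On the principal edge tripartition of a graph}, Ann. Discrete Math. 3 (1978).
\bibitem{studer} L. Studer, \emph{Note on the distortion of $(2,q)$-torus knots}, arXiv:1502.01919.
\bibitem{vas} S. Vasudevan, \emph{Knot distortion via curve combinatorics}, arXiv:2510.01095.
\end{thebibliography}

\end{document}
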